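\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cM}{\check{M}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\git}{/\!\!/}

\begin{document}
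\title[Character varieties of arbitrary degree]{Topology of Galois conjugate character varieties of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the topology of the twisted $\GL_n$, $\SL_n$, and $\PGL_n$ character varieties of a curve of genus $g\geq 2$ depends on the degree, without assuming that it is coprime to $n$. These varieties are singular in general. The varieties of degrees $d$ and $d'$ are homeomorphic exactly when $d\equiv\pm d'\pmod n$. For $g\geq 2^{n+3}n^6$, the same condition classifies their homotopy types and their integral cohomology rings. For degrees coprime to $n$ we prove the cohomological statement in every genus; its $\GL_n$ case was conjectured by Shen and Zhang.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
All varieties and stacks in this paper are complex.

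\subsection{Character varieties of arbitrary degree}
Fix a smooth projective curve $C$ of genus $g\geq 2$ and a rank $n\geq 2$. For any $d\in\BZ$, put
\[
\CR_{n,d}=\Big\{(a_j,b_j)\in\SL_n^{2g}:\ \prod_{j=1}^g[a_j,b_j]=e^{2\pi i d/n}\,\mathrm{Id}\Big\}.
\]
The $n$-torsion subgroup $\Gamma$ of $T=(\BC^*)^{2g}$ acts by rescaling the matrices. The character varieties of degree $d$ for $\SL_n$, $\GL_n$, and $\PGL_n$ are respectively
\[
\cM_{n,d}=\CR_{n,d}\git\PGL_n,\qquad M_{n,d}=(\cM_{n,d}\times T)/\Gamma,\qquad \hM_{n,d}=\cM_{n,d}/\Gamma.
\]
We fix one of the three groups and write $X_d$ for the corresponding variety.

If $\gcd(n,d)=\gcd(n,d')$, then $X_d$ and $X_{d'}$ are Galois conjugate. If
\begin{equation}\label{cond}
d\equiv\pm d'\pmod n,
\end{equation}
they are isomorphic, by the identity or by dualizing representations. Hausel \cite[Problem 3.12]{H} asked whether $M_{n,d}$ and $M_{n,d'}$ are homeomorphic for all $d,d'$ coprime to $n$. Shen and Zhang \cite[Theorem 0.2]{SZ} answered this negatively, with a computer-assisted proof that $M_{5,1}$ and $M_{5,2}$ have different homotopy types in genus $2$.

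Once $\gcd(n,d)>1$, reducible representations appear and $X_d$ is singular. Our first result settles the homeomorphism problem in all degrees.

\begin{thm}\label{homeo}
Let $g\geq 2$, $n\geq 2$, and $d,d'\in\BZ$ be arbitrary. Then $X_d$ and $X_{d'}$ are homeomorphic if and only if \eqref{cond} holds.
\end{thm}

\subsection{Cohomology}
A homotopy equivalence need not respect the singular locus. Moreover, the universal bundle does not exist over that locus, so the usual tautological generators are not available on $X_d$. Our main result is that the cohomology ring nevertheless determines the degree up to sign, once the genus is large.

\begin{thm}\label{main}
Assume one of the following:
\begin{enumerate}
\item[(a)] $g\geq 2^{n+3}n^6$, and $d,d'\in\BZ$ are arbitrary;
\item[(b)] $g\geq 2$, and $d,d'$ are coprime to $n$.
\end{enumerate}
Then the graded rings $H^*(X_d,\BZ)$ and $H^*(X_{d'},\BZ)$ are isomorphic if and only if \eqref{cond} holds. Consequently, $X_d$ and $X_{d'}$ are homotopy equivalent if and only if \eqref{cond} holds.
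\end{thm}

Part (b) for $\GL_n$ is \cite[Conjecture 0.4]{SZ}. The varieties $\hM_{n,d}$ are the connected components of $\mathrm{Hom}(\pi_1(C),\PGL_n)\git\PGL_n$ \cite{Li}. Thus part (a) shows that, in large genus, these $n$ components have exactly $\lfloor n/2\rfloor+1$ homotopy types.

We do not know whether the genus bound in (a) can be removed. For non-coprime degrees and smaller genus, we prove only Theorem \ref{homeo}.

\subsection{Extending tautological classes}\label{intro-taut}
The tautological classes $\alpha_j,\beta_j,\psi_{j,i}$ are defined on the locus $U\subset\cM_{n,d}$ of irreducible representations; see Section \ref{taut}. Let $\BA$ be the free graded-commutative $\BQ$-algebra on these symbols. We write $a\mapsto\bar a$ for the projection to the quotient by the odd generators,
\[
A=\BQ[\alpha_2,\dots,\alpha_n,\beta_2,\dots,\beta_n].
\]
We view $A$ as a ring of polynomials in $x,y\in\BC^n$, subject to $\sum x_i=\sum y_i=0$, through
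\begin{equation}\label{roots}
\alpha_j=\sum_i x_iy_i^{j-1},\qquad \beta_j=\sum_i y_i^j.
\end{equation}
The \emph{degree} of an element of $A$ is its degree in $y$, which is half its cohomological degree. Its \emph{Chern degree} is its total degree in $x$ and $y$.

Put $x_I=\sum_{i\in I}x_i$ and $\Disc=\prod_{i\neq j}(y_i-y_j)$. We define irreducible hypersurfaces in $\Spec A$ as follows. The hypersurface $V_0$ is the zero locus of $\Disc$. For $0<k<n$, the hypersurface $V_k=V_{n-k}$ is the closure of the image of $\{x_I=0\}$, where $|I|=k$. It records the splittings of a bundle into summands of ranks $k$ and $n-k$ with equal slopes. Finally, put $n_0=n/\gcd(n,d)$.

\begin{thm}\label{descent}
There is a homogeneous element $\Xi\in\BA$, of cohomological degree at most $2^{n+2}n^4$, such that the class $\Xi a$ extends from $U$ to $\cM_{n,d}$ for every $a\in\BA$. The zero locus of $\bar\Xi$ is contained in the union of $V_0$ and the $V_k$ with $n_0\mid k$.
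\end{thm}

\subsection{Automorphisms}
The degree bound in Theorem \ref{descent} does not depend on $g$. For large $g$, this lets us reconstruct $A$ from the cohomology ring of $X_d$. An isomorphism of cohomology rings then yields an automorphism of $A$, which is controlled by the following rigidity statement.

\begin{thm}\label{rigid}
Let $\Psi$ be a graded automorphism of $A$, and let $0<k<n$.
\begin{enumerate}
\item[(a)] If $\Psi$ carries $V_k$ onto $V_j$, where $0\leq j<n$, then $j\in\{k,n-k\}$.
\item[(b)] If $n\geq 5$, $2\leq k\leq n-2$, and $\Psi$ preserves $V_k$, then $\Psi$ is induced by $(x,y)\mapsto(sx,ty)$ for some $s,t\in\BQ^*$.
\end{enumerate}
\end{thm}

Galois conjugation forces $s,t=\pm1$, and the integrality of one characteristic class gives $d\equiv sd'\pmod n$. This is how we prove Theorem \ref{main}(a). In the coprime case, the curious hard Lefschetz theorem takes the place of Theorem \ref{rigid}. Theorem \ref{homeo} is reduced to the coprime case by repeatedly passing to singular loci.

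\subsection{Relations to other work}
For moduli of stable bundles of coprime rank and degree, condition \eqref{cond} goes back to Harder--Narasimhan \cite{HN}. The closest earlier work is \cite{SZ}. Besides the example above, it classifies the Higgs moduli spaces of coprime degree as complex analytic spaces. We take from it the plan of dividing by $H^1$, showing that an isomorphism is diagonal on tautological classes, and then comparing integral lattices. Our source of rigidity is different: we use neither the lowest tautological relation nor a computer.

Mellit \cite{M} observed that, in the coprime case, multiplication by the symplectic class determines the Hodge filtration. Section \ref{sec2} uses this idea in degree $4$. The nilpotence arguments of Section \ref{sec4} are modeled on Quillen \cite{Q}. The reconstruction of $A$ is a truncated form of the classical complete integral closure of a domain. For other large genus results on character varieties, see \cite{BJLPZ}.

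\section{Moduli spaces and tautological classes}\label{sec1}

\subsection{Moduli spaces}\label{moduli}
We often omit the subscripts $n,d$. By taking determinants, a subspace invariant under a point of $\CR$ has dimension $k$ divisible by $n_0$. For such $k$, we write $M_k,\cM_k,\CR_k,U_k$ for the spaces of rank $k$ and degree $kd/n$.

We use the following standard facts; see \cite{GM,Si,CB,Li}. The variety $\cM$ is irreducible and normal of dimension $2D$, where $D=(g-1)(n^2-1)$, and $U$ is a smooth dense open subset. Near a sum of two non-isomorphic irreducible representations of ranks $k$ and $n-k$, the variety $\cM$ is analytically the product of a smooth germ and the cone
\begin{equation}\label{cone}
\{u\in\mathfrak{sl}_b:\ \operatorname{rk}u\leq 1\},\qquad b=(2g-2)k(n-k).
\end{equation}
Fix a line bundle $\CL$ of degree $d$ on $C$. Non-abelian Hodge theory identifies the manifold $U$ with the moduli space of stable traceless Higgs bundles of determinant $\CL$, and it matches the universal projective bundles topologically.

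\subsection{Tautological classes}\label{taut}
A point of $\CR$ defines a projectively flat bundle of degree $d$ on $C$ \cite[Section 6]{AB}. These bundles form a $\GL_n$-equivariant topological vector bundle $E$ on $C\times\CR$, and the construction is compatible with direct sums. The class $\ch^\circ=\ch(E)e^{-c_1(E)/n}$ depends only on $\BP(E)$. For $2\leq j\leq n$, put
\[
\alpha_j=(j-1)!\int_C\ch^\circ_j,\qquad \beta_j=j!\,\ch^\circ_j|_{\mathrm{pt}},
\]
and let $\psi_{j,i}$, for $1\leq i\leq 2g$, be the K\"unneth components of $\ch_j^\circ$ along $H^1(C)$. All of these have Chern degree $j$. We obtain homomorphisms
\[
\BA\to H^*_{\PGL_n}(\CR,\BQ)^\Gamma\to H^*(U,\BQ).
\]
Formula \eqref{roots} says that, modulo odd classes, $\ch^\circ$ has Chern roots $y_i+x_i\omega$, where $\omega\in H^2(C,\BZ)$ is the point class.

Let $E_0=E|_{\mathrm{pt}}$ and $\kappa=c_1(E_0)$. Let $\CW$ be the $K$-theoretic pushforward of $E\otimes K_C^{1/2}$ along $C$. Since the determinant is fixed, $c_1(E)=\kappa+d\omega$, and Riemann--Roch gives
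\begin{equation}\label{RR}
\begin{aligned}
\ch(E_0)&=e^{\kappa/n}\big(n+\tfrac12\beta_2+\cdots\big),\\
\ch(\CW)&=e^{\kappa/n}\big(d+\alpha_2+\tfrac12(\alpha_3+\tfrac dn\beta_2)+\cdots\big).
\end{aligned}
\end{equation}

For $a\in A$ and $\mathbf d,\mathbf y\in\BZ^n$, we write $a(\mathbf d,\mathbf y)$ for the value of $a$ at the point $(x,y)$ obtained by subtracting from each of $\mathbf d$ and $\mathbf y$ the mean of its entries. Put
\[
N_0=(g-1)(n-1)-1.
\]

\begin{prop}\label{range}
The following hold for every $d$.
\begin{enumerate}
\item[(a)] The map $\BA\to H^*(U,\BQ)$ is bijective in cohomological degrees $\leq 2N_0$. Hence a class $c$ of such a degree, on $U$ or on $\cM$, has an image $\bar c\in A$.
\item[(b)] If $c$ is integral and $\sum d_i=d$, then $\bar c(\mathbf d,\mathbf y)\in\BZ$.
\item[(c)] If $c$ is integral of even degree and $\bar c=0$, then $c^\ell=0$ in $H^*(U,\BF_\ell)$ for every prime $\ell>n$.
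\item[(d)] If $n\geq 3$, then $U$ and $\cM$ are simply connected.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathfrak B$ be the smooth stack of rank $n$ bundles $F$ with an isomorphism $\det F\simeq\CL$. Let $\mathfrak N$ be its rigidification along $\mu_n$. The two stacks have the same cohomology over $\BZ[1/n]$. Restriction to the $1$-skeleton of $C$ gives a fibration
\[
\Omega\SU(n)\to\mathfrak B\to\mathrm{Map}\big(\textstyle\bigvee_{2g}S^1,B\SU(n)\big).
\]
In particular, $\mathfrak B$ and $\mathfrak N$ are simply connected. By the calculation of Atiyah--Bott \cite[Section 2]{AB}, the integral spectral sequence degenerates and $H^*(\mathfrak B,\BQ)=\BA$. The cohomology of the base is a polynomial ring tensored with an exterior algebra, and that of the fiber is free and even. So the quotient of $H^*(\mathfrak B,\BZ)$ by the ideal generated by odd classes is torsion free.

Let $\mathfrak N^s\subset\mathfrak N$ be the stable locus. A non-stable bundle is an extension in which the slope $\mu_1$ of the subbundle is at least the slope $\mu_2$ of the quotient. If the ranks are $k$ and $n-k$, such extensions sweep out a locus of codimension at least $k(n-k)(g-1+\mu_1-\mu_2)\geq N_0+1$.

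We claim that the complement of $T^*\mathfrak N^s$ in the Higgs model of $U$ also has codimension at least $N_0+1$. The traceless Higgs fields on $F$ form a space of dimension $D+h^0(\mathrm{End}_0F)$. It is therefore enough to show that the pairs $(F,\phi)$, with $F\in\mathfrak N$ and $0\neq\phi\in H^0(\mathrm{End}_0F)$, form a stack of dimension at most $D-N_0-1$. Consider bundles of arbitrary determinant with a nilpotent endomorphism $\phi$ such that $\mathrm{im}\,\phi^{i-1}/\mathrm{im}\,\phi^i$ has rank $r_i$. They form a stack of dimension $(g-1)\sum r_i^2$; see \cite[Section 6]{BDH} or \cite[Section 3]{Sch}. After decomposing $F$ into generalized eigenspaces, our stack has pieces of dimension at most
\[
(g-1)\sum r_i^2+n-g,
\]
where $(r_i)$ is a partition of $n$ with at least two parts. Here $n$ bounds the number of eigenvalues, and $-g$ accounts for the determinant, the trace, and the scalar automorphisms. The claim follows from $\sum r_i^2\leq n^2-2(n-1)$.

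Thus $U$, $\mathfrak N^s$, and $\mathfrak N$ have the same integral cohomology in degrees $\leq 2N_0$. They have the same fundamental group if $N_0\geq 1$. This proves (a), and also (d), since $\cM$ is normal.

For (b), choose line bundles $\CL_i$ of degrees $d_i$ with product $\CL$. The family $\bigoplus\CL_i\boxtimes\CO(y_i)$ defines a map $B\BC^*\to\mathfrak N$. It pulls $c$ back to $\bar c(\mathbf d,\mathbf y)$ times a power of $c_1(\CO(1))$.

In (c), the torsion freeness above shows that, over $\BZ[1/n]$, the class $c$ is a sum of products of two odd classes. These products commute and have square zero modulo $\ell$. Hence $c^\ell=0$ modulo $\ell$.
\end{proof}

\subsection{Lattices and Galois conjugation}\label{lattices}
Assume $N_0\geq 1$, so that $H^1(\cM,\BQ)=0$. Put $H_d=H^*(\cM,\BQ)$ in the $\SL_n$ case, and $H_d=H^*(\cM,\BQ)^\Gamma$ in the other two cases. Pullback along $\cM\to X_d$ identifies $H_d$ with the quotient of $H^*(X_d,\BQ)$ by the ideal generated by $H^1$. Let $L_d\subset H_d$ be the image of $H^*(X_d,\BZ)$. As in \cite[Section 2.1]{SZ}, an isomorphism of integral cohomology rings induces a graded ring isomorphism
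\begin{equation}\label{phi}
\varphi:H_d\xrightarrow{\simeq}H_{d'},\qquad \varphi(L_d)=L_{d'}.
\end{equation}
Let $\check L_d$ be the image of $H^*(\cM,\BZ)$ in $H^*(\cM,\BQ)$. The quotient map $\cM\to\hM$ factors through $X_d$, so the transfer for this quotient gives
\begin{equation}\label{transfer}
\Big(\sum_{\gamma\in\Gamma}\gamma^*\Big)\check L_d\subset L_d\subset\check L_d,\qquad n^{2g}(\check L_d\cap H_d)\subset L_d.
\end{equation}
Let $B_d\subset A$ be the group of elements $\bar c$, for $c\in L_d$ of degree $\leq 2N_0$.

\begin{lem}\label{galois}
Assume $\gcd(n,d)=\gcd(n,d')$. If $a\in A$ is homogeneous for both gradings, then $\BQ a\cap B_d=\BQ a\cap B_{d'}$.
\end{lem}

\begin{proof}
We use the argument of \cite[Section 1.3]{SZ}, which does not need coprimality. Fix a prime $p$ and an automorphism of $\BC$ sending $e^{2\pi id/n}$ to $e^{2\pi id'/n}$. It identifies the \'etale cohomology over $\BZ_p$ of the diagrams $U\to X_d$ for the two degrees. The tautological classes are the K\"unneth components of classes pulled back along the evaluation morphism $\Delta_C\times U\to B\PGL_n$, where $\Delta_C$ is a simplicial set modeling $C$ \cite{Sh}. Conjugation commutes with this morphism and acts trivially on $H^*(\Delta_C)$. On $H^{2j}(B\PGL_n,\BQ_p)$ it acts by $\chi^j$, for a unit $\chi\in\BZ_p^*$. So multiplication by $\chi^j$ in Chern degree $j$ carries $B_d\otimes\BZ_p$ onto $B_{d'}\otimes\BZ_p$. These two lattices therefore meet $\BQ_pa$ in the same subgroup, for every $p$.
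\end{proof}

\section{Coprime degrees and proof of Theorem \ref{main}(b)}\label{sec2}

We prove a version for Cartesian powers, since it is needed in Section \ref{sec3}.

\begin{prop}\label{powers}
Let $d,d'$ be coprime to $n$, and let $r\geq 1$. If $H^*(X_d^r,\BZ)$ and $H^*(X_{d'}^r,\BZ)$ are isomorphic graded rings, then \eqref{cond} holds.
\end{prop}

Suppose for the rest of this section that such an isomorphism exists and that \eqref{cond} fails. Then $n\geq 5$. Exchanging $d$ and $d'$ if necessary, we may assume $d'\not\equiv\pm1\pmod n$.

\subsection{A canonical line in degree four}
Here $U=\cM$, and Proposition \ref{range}(a) gives
\[
H_d^1=0,\qquad H_d^2=\BQ\alpha_2,\qquad H_d^4=\BQ\alpha_2^2\oplus\BQ\alpha_3\oplus\BQ\beta_2.
\]
The ring $R=H^*(\cM,\BQ)^\Gamma$ is generated by tautological classes \cite{Ma}, and the Chern degree defines a second grading $R=\bigoplus R^k_{(j)}$ on it \cite{Sh}. The curious hard Lefschetz theorem \cite{M} gives isomorphisms
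\[
\alpha_2^{D-j}:R^k_{(j)}\xrightarrow{\simeq}R^{k+2D-2j}_{(2D-j)},\qquad j\leq D.
\]
It is stated in \cite{M} for $H^*(M,\BQ)=H^*(T,\BQ)\otimes R$. It passes to $R$, because an off-center Jordan block in $R$ would produce one in the tensor product.

It follows that $\alpha_2^D$ and $\alpha_2^{D-2}\beta_2$ are nonzero. They are linearly independent, since their Chern degrees differ. On the other hand, $\alpha_2^{D+1}=0$, and $\alpha_2^{D-2}\alpha_3$ lies in $R^{2D}_{(2D-1)}\simeq R^2_{(1)}=0$. Hence
\begin{equation}\label{kernel}
\ker\big(\alpha_2^{D-2}:H_d^4\to H_d^{2D}\big)=\BQ\alpha_3.
\end{equation}

Our isomorphism induces $H_d^{\otimes r}\simeq H_{d'}^{\otimes r}$, carrying $L_d^{\otimes r}$ onto $L_{d'}^{\otimes r}$. We mark the factors by superscripts. The $(D+1)$-st power of $\sum c_i\alpha_2^{(i)}$ vanishes exactly when at most one $c_i$ is nonzero. After reordering the factors, the line $\BQ\alpha_2^{(1)}$ is therefore preserved. By \eqref{kernel} and the K\"unneth formula, the kernel of $(\alpha_2^{(1)})^{D-2}$ in degree $4$ is $\BQ\alpha_3^{(1)}$, so this line is preserved too. By Lemma \ref{galois}, both eigenvalues are $\pm1$. Restricting to the first factors, we obtain a ring homomorphism $\varphi:H_d\to H_{d'}$ with
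\[
\varphi(L_d)\subset L_{d'},\qquad \varphi(\alpha_2)=\pm\alpha_2,\qquad \varphi(\alpha_3)=\mu\alpha_3,\qquad \mu=\pm1.
\]

\subsection{Proof of Proposition \ref{powers}}
Since $\gcd(n,d)=1$, there is a universal bundle on $C\times\cM_{n,d}$, to which \eqref{RR} applies. Put $\CV=n\CW-dE_0$. Then
\[
c_1(\CV)=n\alpha_2,\qquad \ch_2(\CV)=\tfrac n2\alpha_3+\kappa\alpha_2,\qquad c_1(\CW)=\alpha_2+\tfrac dn\kappa.
\]
This gives the integral class
\[
w=d\,c_2(\CV)+c_1(\CV)c_1(\CW)=\tfrac{dn}{2}(n\alpha_2^2-\alpha_3)+n\alpha_2^2.
\]
By \eqref{transfer}, $n^{2g}w^m\in L_d$ for every $m$. Hence $n^{2g}\varphi(w)^m$ is integral on $\cM_{n,d'}$.

We test this on a projective space of extensions. Write $n=n_1+n_2$ and $d'=d_1+d_2$, with $n_1,n_2>0$ and
\[
n_1d'-nd_1=n_1d_2-n_2d_1=1.
\]
Choose stable traceless Higgs bundles $F_i$ of rank $n_i$ and degree $d_i$, so that $F_1\oplus F_2$ has the prescribed determinant.

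Every non-split Higgs extension $0\to F_1\to F\to F_2\to 0$ is stable. Indeed, a stable destabilizing Higgs subsheaf has slope larger than $d_1/n_1$, so it maps nontrivially to $F_2$. No fraction with denominator less than $n$ lies strictly between $d_1/n_1$ and $d_2/n_2$. The subsheaf thus has slope $d_2/n_2$ and maps isomorphically to $F_2$, which splits the extension.

By Riemann--Roch, the space of Higgs extensions has dimension at least $2(g-1)n_1n_2$. Its projectivization $\BP$ maps to $\cM_{n,d'}$, and the corresponding family is an extension of $F_2$ by $F_1\boxtimes\CO(1)$. With $\eta=c_1(\CO(1))$, formula \eqref{roots} gives
\[
\alpha_2|_\BP=-\frac{\eta}{n},\qquad \alpha_3|_\BP=\frac{n_1-n_2}{n^2}\,\eta^2.
\]
So $\varphi(w)|_\BP=c\,\eta^2$, where $c=(dn_2+1)/n$ if $\mu=1$, and $c=(dn_1+1)/n$ if $\mu=-1$. Since $n_1d'\equiv 1\pmod n$ and \eqref{cond} fails, $c$ is not an integer. Choose a prime $p$ with $v_p(c)<0$.

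For $m=(g-1)n_1n_2-1$ we have $\eta^{2m}\neq 0$. Hence $n^{2g}c^m\in\BZ$, and $m\leq 2g\,v_p(n)$. As $g\geq 2$, this implies
\[
n_1n_2-1\leq 4v_p(n).
\]
Now $n_1,n_2\geq 2$, because $d'\not\equiv\pm1$. If $n$ is odd, then $n_1n_2-1\geq 2n-5>4v_p(n)$. If $n$ is even, then $n\geq 8$ and $n_1,n_2\geq 3$, so $n_1n_2-1\geq 3n-10>4\log_2n$. Both cases are contradictory. This proves Proposition \ref{powers}, and the case $r=1$ is Theorem \ref{main}(b). \qed

\section{Singular loci and proof of Theorem \ref{homeo}}\label{sec3}

\subsection{The non-manifold locus}
For a variety $Y$, let $\Sigma(Y)$ be the closed set of points at which $Y$ is not a topological manifold. If $n_0<n$, put
\[
P=\{(\rho_1,\rho_2)\in M_{n_0}\times M_{n-n_0}:\ \det\rho_1\det\rho_2=1\}.
\]
Pulling back $\exp:\BC^{2g}\to T$ along $\det\rho_1$ gives a covering
\begin{equation}\label{cover}
\cM_{n_0}\times\cM_{n-n_0}\times\BC^{2g}\to P.
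\end{equation}
In particular, $P$ is irreducible and normal.

\begin{lem}\label{sing}
\begin{enumerate}
\item[(a)] We have $\Sigma(\cM)=\cM\smallsetminus U$. If $n_0<n$, this set has a unique irreducible component of maximal dimension. Its normalization is $P$ if $n>2n_0$, and $P/\mathfrak S_2$ if $n=2n_0$.
\item[(b)] For fixed $g$ and $n$, the dimension of $\Sigma(X_d)$ determines $n_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The link of the cone \eqref{cone} is the sphere bundle of $T^*\BP^{b-1}$. It has dimension at least $3$ and nonzero integral $H^2$. So sums of two non-isomorphic irreducible representations are not manifold points. Such sums are dense in $\cM\smallsetminus U$, which proves the first assertion. The component with summands of ranks $k$ and $n-k$ has dimension
\begin{equation}\label{dim}
(2g-2)\big(k^2+(n-k)^2-1\big)+2.
\end{equation}
This is strictly decreasing for $k\leq n/2$, so it is maximal at $k=n_0$. The direct sum map $P\to\cM$ is finite, and it is generically injective up to exchanging summands of equal rank. This proves (a), and also (b) for $\SL_n$ and $\GL_n$.

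For $\PGL_n$, note that an irreducible representation fixed by a character of order $o>1$ is induced from the associated cyclic cover of $C$. Such points form a subset of $U$ of dimension at most $(2g-2)(n^2/o-1)$, which is smaller than every value of \eqref{dim}. The same estimate in ranks $n_0$ and $n-n_0$ shows that no nontrivial $\gamma\in\Gamma$ fixes the summands of a general point of $P$. Nor does $\gamma$ exchange them, since $\det\rho_1$ is general. Thus $\Sigma(\hM)$ has dimension \eqref{dim} with $k=n_0$ if $n_0<n$, and has smaller dimension if $n_0=n$.
\end{proof}

We also use the following form of the uniqueness of Fox completions \cite{F}.

\begin{lem}\label{fox}
Let $Y\to V$ and $Y'\to V'$ be finite morphisms from irreducible normal varieties, and let $\Phi:V\to V'$ be a homeomorphism. Suppose that $\Phi$ lifts to a homeomorphism between open subsets of $Y$ and $Y'$ whose complements have topological codimension at least $2$. Then it lifts to a homeomorphism $Y\to Y'$.
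\end{lem}

\begin{proof}
By normality, the given open subset of $Y$ is dense and meets every connected open subset in a connected set. Hence $Y$ is its Fox completion over $V$. The same holds for $Y'$.
\end{proof}

In particular, a homeomorphism $\Phi:V\to V'$ of irreducible varieties lifts to the normalizations: apply the lemma to $V^{\mathrm{reg}}\cap\Phi^{-1}({V'}^{\mathrm{reg}})$.

\subsection{Proof of Theorem \ref{homeo}}
Let $\Phi:X_d\to X_{d'}$ be a homeomorphism. We use primes for objects associated with $d'$. By Lemma \ref{sing}(b), $n_0=n_0'$. If $n_0\leq 4$, then \eqref{cond} is automatic, so assume $n_0\geq 5$. All the $\cM_k$ are then simply connected, by Proposition \ref{range}(d).

We first claim that there is a homeomorphism
\begin{equation}\label{induct}
\cM_{n_0}^r\times\cM_k\times\BC^a\ \cong\ (\cM'_{n_0})^r\times\cM'_k\times\BC^a
\end{equation}
with $r=0$, $k=n$, and some $a\geq 0$. For $\SL_n$ this is the hypothesis. For $\GL_n$ we pass to universal covers.

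For $\PGL_n$, let $O\subset\hM$ be the open set of points $z$ such that both $z$ and $\Phi(z)$ are free $\Gamma$-orbits of irreducible representations. By the dimension estimates above, its preimage $\widetilde O\subset U$ has a closed complement of topological codimension at least $4$. By Alexander duality, $\widetilde O$ is connected and $H_1(\widetilde O,\BZ)=H_1(U,\BZ)=0$. Since $\Gamma$ is abelian, $\widetilde O$ is the maximal abelian cover of $O$. The same holds for $d'$. So $\Phi$ lifts to these covers, and Lemma \ref{fox} proves the claim.

Now suppose that \eqref{induct} holds with $k\geq 3n_0$. On both sides, pass successively to the top-dimensional component of the non-manifold locus, to its normalization, and to the universal cover. By Lemmas \ref{sing} and \ref{fox} and by \eqref{cover}, we obtain \eqref{induct} with $(r,k,a)$ replaced by $(r+1,k-n_0,a+2g)$.

If $k=2n_0$, the normalization is instead $\cM_{n_0}^r\times(P/\mathfrak S_2)\times\BC^a$. Here $P$ is smooth. The fixed locus of $\mathfrak S_2$ has complex codimension at least $2$, and it is a disjoint union of copies of $\cM_{n_0}$. Its image is therefore $\Sigma(P/\mathfrak S_2)$. Passing to a connected component of the non-manifold locus gives \eqref{induct} with $k=n_0$.

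In all cases we find that $\cM_{n_0}^{r+1}$ and $(\cM'_{n_0})^{r+1}$ are homotopy equivalent for some $r\geq 0$. Proposition \ref{powers} gives $n_0d/n\equiv\pm n_0d'/n\pmod{n_0}$, which is \eqref{cond}. \qed

\section{A distinguished tautological class and proof of Theorem \ref{descent}}\label{sec4}

\subsection{Orbit types}
Let $K=\mathrm{PU}(n)$. Let $Z\subset\CR$ be the set of tuples whose Hermitian norm is minimal in their orbit. Then $Z$ is a $K$-equivariant deformation retract of $\CR$, and $Z/K=\cM$ \cite{Ne}. Let $Z^\red$ be the preimage of $\cM\smallsetminus U$. Since $K$ acts freely outside $Z^\red$, we have
\begin{equation}\label{relative}
H_K^*(Z,Z^\red;\BZ)=H^*(\cM,\cM\smallsetminus U;\BZ).
\end{equation}

A point of $Z$ is an orthogonal sum of irreducible representations. Its stabilizer in $\UU(n)$ is conjugate to a group $G=\prod\UU(m_i)$, acting on $\BC^n=\bigoplus\BC^{n_i}\otimes\BC^{m_i}$. The normalizer $N_G$ is generated by $G$ and
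\[
N'_G=\Big(\prod\SU(n_i)\Big)\rtimes W,
\]
where $W$ permutes the indices with equal $(n_i,m_i)$. Let $Y_G$ be the set of points with stabilizer exactly $G$. The corresponding orbit type is $Z_G=\UU(n)\times_{N_G}Y_G$.

Filter $Z$ by the closed sets $\{\dim G\geq i\}$, for $1\leq i\leq n^2$. By the slice theorem and the connectedness of the stabilizers, the orbit types are open and closed in each successive difference. If one class vanishes on a closed semialgebraic subset and another on its complement, their product is zero. Therefore:
\begin{equation}\label{nilp}
\text{a class vanishing on each orbit type has zero $n^2$-th power.}
\end{equation}
This applies to equivariant classes on $Z$ or $Z^\red$, and to classes on $\cM$.

\begin{lem}\label{quillen}
Let $\ell>n$ be a prime. Every element of the kernel of $H^*(\cM,\BF_\ell)\to H_K^*(Z,\BF_\ell)$ has zero $n^2$-th power.
\end{lem}

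\begin{proof}
The group $N_G/G$ acts freely on $Y_G$, with quotient $Z_G/K$. The surjection $N'_G\to N_G/G$ has kernel $\prod\mu_{n_i}$, of order prime to $\ell$. So the composition
\[
H^*(Z_G/K,\BF_\ell)\to H_K^*(Z_G,\BF_\ell)\to H_{N'_G}^*(Y_G,\BF_\ell)
\]
is an isomorphism. An element of the kernel thus vanishes on each $Z_G/K$, and \eqref{nilp} applies.
\end{proof}

Put
\[
N=(n-1)(g-n)-1\leq N_0.
\]

\begin{lem}\label{depth}
For any field $\BF$, the restriction $H_K^j(Z,\BF)\to H^j(U,\BF)$ is bijective for $j\leq 2N$.
\end{lem}

\begin{proof}
The subvariety $\CR\subset\SL_n^{2g}$ is locally defined by $n^2-1$ equations. Restriction to the zero locus of one function sends ${}^pD^{\geq 0}$ to ${}^pD^{\geq -1}$ \cite[4.1.10]{BBD}. Hence $\BF_\CR[(2g-1)(n^2-1)]$ lies in ${}^pD^{\geq 0}$. The reducible tuples have codimension at least $(2g-1)(n-1)$ in $\SL_n^{2g}$. So the cohomology of $\CR$ with supports in the reducible locus vanishes in degrees less than
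\[
(2g-1)(n-1)-(n^2-1)\geq 2N+2.
\]
The Borel spectral sequence gives the same vanishing equivariantly, and the lemma follows.
\end{proof}

\subsection{The class $\Xi$}
Decompose the Chern polynomial of $E$ according to $H^0(C)$, $H^1(C)$, and $H^2(C)$:
\[
\sum_j(-1)^jc_j(E)z^{n-j}=f(z)+\phi(z)-\theta(z)\omega.
\]
Treat the K\"unneth components of the $c_j(E)$ as free variables over $\BZ$, except that $\int_Cc_1(E)=d$. Adjoin the roots $y_i$ of $f$, and invert $\Disc$. Each $y_i$ then lifts uniquely to a root $y_i+\epsilon_i+d_i\omega$ of the whole polynomial, given by
\[
f'(y_i)\epsilon_i=-\phi(y_i),\qquad f'(y_i)d_i\omega=\theta(y_i)\omega-\phi'(y_i)\epsilon_i-\tfrac12f''(y_i)\epsilon_i^2.
\]
Thus $f'(y_i)^3d_i$ is a polynomial with integer coefficients. Since $f'(y_i)^2$ divides $\Disc$, so is $\Disc^2d_i$. Define
\[
\Delta=\prod_I\Big(\Disc^2\cdot\Big(\sum_{i\in I}d_i-\frac{|I|d}{n}\Big)\Big),\qquad \Xi=n\,(n!\,\Delta)^{n^2}.
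\]
Here $I$ runs over the nonempty proper subsets of $\{1,\dots,n\}$ with $n_0\mid|I|$, so that $|I|d/n\in\BZ$.

The polynomial $\Delta$ is symmetric in the $y_i$, so it defines a class in $H_{\UU(n)}^*(Z,\BZ)$. It is unchanged when a common class is added to all the roots. Rationally, it is therefore given by an element of $\BA$, and
\begin{equation}\label{barxi}
\bar\Xi=n\Big(n!\prod_I(\Disc^2\,x_I)\Big)^{n^2}.
\end{equation}
This depends on $d$ only through $n_0$. Its degree $e$ satisfies
\[
e\leq e_0:=2^{n+1}n^4.
\]

\begin{lem}\label{vanish}
The class $(n!\,\Delta)^{n^2}$ vanishes in $H_{\UU(n)}^*(Z^\red,\BZ)$.
\end{lem}

\begin{proof}
Substitute $c(E)=c(E_1)c(E_2)$ in the polynomial $\Delta$, where $E_1$ has rank $0<k<n$ and degree $kd/n$. The result is identically zero. Indeed, this can be checked in the universal ring after adjoining the roots and inverting $\Disc$. There the factor indexed by the roots of $E_1$ vanishes, by uniqueness of the lifts.

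Let $Z_G\subset Z^\red$ be an orbit type, and let $\mathbb T$ be the diagonal maximal torus of $N_G$. Both $\mathbb T$ and the tuples in $Y_G$ preserve the first copy of $\BC^{n_1}$ and its orthogonal complement. So $E$ splits as above, and $\Delta=0$ in $H_{\mathbb T}^*(Y_G,\BZ)$. By the transfer, the class $\Delta\in H_{N_G}^*(Y_G,\BZ)=H_{\UU(n)}^*(Z_G,\BZ)$ is killed by the Euler characteristic
\[
\chi(N_G/\mathbb T)=|W|\prod n_i!\,m_i!.
\]
This is the order of a subgroup of $\mathfrak S_n$, so it divides $n!$. Now apply \eqref{nilp}.
\end{proof}

\subsection{Proof of Theorem \ref{descent}}
The theorem follows from \eqref{barxi} and part (a) of the next proposition.

\begin{prop}\label{sigma}
There is a linear map $\sigma:\BA\to H^*(\cM,\BQ)^\Gamma$, raising cohomological degrees by $2e$, with the following properties.
\begin{enumerate}
\item[(a)] The class $\sigma(a)$ pulls back to $\Xi a$ in $H_K^*(Z,\BQ)$.
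\item[(b)] If $c\in H^*(\cM,\BQ)$ pulls back to the class of $b\in\BA$, then $c\,\sigma(a)=\sigma(ba)$. In particular, $\sigma(a)\sigma(b)=\sigma(1)\sigma(ab)$.
\item[(c)] If $a$ is integral in $H_{\UU(n)}^*(Z,\BQ)$, then $n^{2g}\sigma(a)\in L_d$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{vanish}, $(n!\,\Delta)^{n^2}$ lifts to a class $\tilde\xi\in H_{\UU(n)}^{2e}(Z,Z^\red;\BZ)$. The subgroup $\UU(n-1)\subset\UU(n)$ embeds in $K$, with quotient $\BP^{n-1}$. Let $\tau:H_{\UU(n)}^*\to H_K^*$ be restriction to $\UU(n-1)$, followed by integration along $\BP^{n-1}$ against the Euler class of its tangent bundle. This map is defined integrally, in both absolute and relative cohomology. It is $H_K^*(Z)$-linear, and $\tau(1)=n$.

Put $\xi=n^{-2g}\sum_{\gamma\in\Gamma}\gamma^*\tau(\tilde\xi)$. Its image in $H_K^*(Z,\BQ)$ is $\Xi$. Define $\sigma(a)$ to be the image of $\xi a$ in $H^*(\cM,\BQ)$, using \eqref{relative}. Then (a) is clear, and (b) holds because \eqref{relative} is $H^*(\cM)$-linear. Finally, $n^{2g}\xi a=\sum_\gamma\gamma^*\tau(\tilde\xi a)$, so (c) follows from \eqref{transfer}.
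\end{proof}

Conversely, the hypersurfaces $V_k$ with $n_0\mid k$ cannot be avoided.

\begin{lem}\label{converse}
Let $0<k<n$ be divisible by $n_0$. Let $q\in A$ be homogeneous of degree at most $\min(g-2,N)-2$. If $q$ and $q\beta_2$ are both images of rational classes on $\cM$, then $q$ vanishes on $V_k$.
\end{lem}

\begin{proof}
Let $c$ be either of the two classes. By Lemma \ref{depth} and Proposition \ref{range}(a), its pullback to $H_{\PGL_n}^*(\CR,\BQ)$ is given by an element of $\BA$.

Pull it back further along the direct sum map from the irreducible loci of $\CR_k$ and $\CR_{n-k}$. This map is equivariant for $\SL_k\times\SL_{n-k}\times\BC^*$, where $\BC^*$ has weights $n-k$ and $-k$ on the two summands. The equivariant cohomology of the source is $H^*(U_k\times U_{n-k},\BQ)[u]$. The image of $c$ does not involve $u$, since it comes from the map $U_k\times U_{n-k}\to\cM$.

Now apply Proposition \ref{range}(a) in ranks $k$ and $n-k$; in rank one the space is a point. We find that, on $\{x_I=0\}$ with $|I|=k$, the polynomial $\bar c$ is invariant under
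\[
y_i\mapsto y_i+(n-k)u\quad(i\in I),\qquad y_i\mapsto y_i-ku\quad(i\notin I).
\]
This holds for $q$ and $q\beta_2$, but not for $\beta_2$. Hence $q=0$ on $\{x_I=0\}$.
\end{proof}

\section{Automorphisms and proof of Theorem \ref{rigid}}\label{sec5}

\subsection{Coordinates}
Put
\begin{align*}
f(z)&=\prod_i(z-y_i)=z^n+f_2z^{n-2}+\dots+f_n,\\
h(z)&=f(z)\sum_i\frac{x_i}{z-y_i}=h_1z^{n-2}+\dots+h_{n-1}.
\end{align*}
Since $h/f=\sum_j\alpha_jz^{-j}$, the coefficients $f_i$ and $h_i$ freely generate $A$. Each has degree $i$. Outside $V_0$, the pair $(x,y)$ gives local analytic coordinates, in which $V_k$ is the union of the hyperplanes $x_I=0$ with $|I|=k$.

Let $\Omega\subset\Spec A$ be the open set where $f$ has at least $n-1$ distinct roots. Near a point of $\Omega\cap V_0$, write
\[
f=\big((z-y_0)^2-v\big)\prod_{i\geq 3}(z-y_i),\qquad
\frac hf=\frac{a(z-y_0)+b}{(z-y_0)^2-v}+\sum_{i\geq 3}\frac{x_i}{z-y_i}.
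\]
Then $v$, $b$, and the $x_i,y_i$ with $i\geq 3$ are local coordinates. We have $a=-\sum_{i\geq 3}x_i$ and $x_{1,2}=(a\pm b/\sqrt v)/2$. Consider the rational function
\[
Q_k=\Disc^{\binom{n-2}{k-1}}\prod_{|I|=k}x_I
\]
on $\Spec A$. In this chart it equals a unit times
\begin{equation}\label{chart}
\prod_{|J|=k-1}\big(v(a+2x_J)^2-b^2\big)\prod_{|J|=k}x_J\prod_{|J|=n-k}x_J,
\end{equation}
where $J\subset\{3,\dots,n\}$. So $Q_k$ is a polynomial not divisible by $\Disc$. Up to a constant, it is therefore a power of the equation of $V_k$.

\subsection{Proof of Theorem \ref{rigid}(a)}
The common zero locus of all elements of degrees $1,\dots,n-1$ is the line $\{f=z^n+f_n,\ h=0\}$. It is preserved by $\Psi$. It lies in $V_k$ but not in $V_0$, so $j\neq 0$.

At a nonzero point of this line, $Q_k$ has multiplicity $\binom nk$. Its degree is $n(n-1)\binom{n-2}{k-1}$. The ratio of degree to multiplicity for the equation of $V_k$ is therefore $k(n-k)$. Since $\Psi$ preserves this ratio, $j(n-j)=k(n-k)$. \qed

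\subsection{Proof of Theorem \ref{rigid}(b)}
Let $S\subset\Spec A$ be the locus where $f$, $f'$, and $h$ have a common root. Eliminating $f_n$, $f_{n-1}$, and $h_{n-1}$ shows that
\[
A[z]/(f,f',h)=\BQ[z,f_2,\dots,f_{n-2},h_1,\dots,h_{n-2}].
\]
The spectrum of this ring is finite and birational over $S$. So $S$ is irreducible of codimension $2$, and this is its normalization.

\medskip
\noindent{\bf Step 1.} We show that $\Psi$ preserves $S$.

Call an irreducible subvariety of codimension $2$ in $\Spec A$ \emph{tangential} if, at its general point, $V_k$ has two distinct smooth branches with the same tangent space. In the chart \eqref{chart}, the locus $S$ is $\{v=b=0\}$. The hypotheses on $n$ and $k$ ensure that at least two of the forms $a+2x_J$ are not proportional. Hence $S$ is tangential.

It is the only tangential subvariety meeting $\Omega$. Indeed, outside $V_0$ the branches of $V_k$ are distinct hyperplanes. The other components of $V_k\cap V_0\cap\Omega$ are locally of the form $\{v=x_J=0\}$, and $V_k$ is smooth at their general points.

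It remains to see that the image of $S$ meets $\Omega$. The grading defines a $\BC^*$-action on $\Spec A$. Let $\Pi$ be the set of points with trivial stabilizer at which all elements of degrees $1,\dots,n-2$ vanish. It is preserved by $\Psi$. At a point of $\Pi$ we have $f=z^n+f_{n-1}z+f_n$, and $f_n\neq 0$, since otherwise $\mu_{n-1}$ would fix the point. Then $nf-zf'$ is a nonzero polynomial of degree at most one, so $\Pi\subset\Omega$. Finally, $(f,h)=(z^n-nz+n-1,0)$ lies in $S\cap\Pi$.

\medskip
\noindent{\bf Step 2.} We determine $\Psi$.

By Step 1, $\Psi$ lifts to a graded automorphism of $A[z]/(f,f',h)$, where $\deg z=1$. The lift sends $z$ to $tz+ch_1$, with $t\neq 0$. Extend $\Psi$ to $A[z]$ by this formula. It then preserves the ideal $(f,f',h)$. Comparing degrees, we find that $\Psi(f')$ and $\Psi(h)$ lie in $\BQ f'+\BQ h$, and that
\[
\Psi(f)=c_0f+\lambda_1f'+\lambda_2h,\qquad c_0\in\BQ,\quad \lambda_1,\lambda_2\in\BQ z+\BQ h_1.
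\]
Differentiate in $z$, and use $\Psi(f)'=t\,\Psi(f')$. This gives
\[
\lambda_1f''+\lambda_2h'\in\BQ f'+\BQ h.
\]
The left side involves neither $f_{n-1}$ nor $h_{n-1}$, so it is zero. Its coefficient of $f_{n-2}$ is $2\lambda_1$. Hence $\lambda_1=0$, and then $\lambda_2=0$.

So $\Psi(f)=c_0f$. The coefficients of $z^n$ and $z^{n-1}$ give $c_0=t^n$ and $c=0$, whence $\Psi(f_i)=t^if_i$. Since $\Psi(h)$ has degree at most $n-2$ in $z$, it is a multiple of $h$. Thus $\Psi(h_i)=st^ih_i$ for some $s\in\BQ^*$. \qed

\section{Integral cohomology and proof of Theorem \ref{main}(a)}\label{sec6}

Assume $g\geq 2^{n+3}n^6=4n^2e_0$, and let $\varphi$ be an isomorphism as in \eqref{phi}. We may take $1\leq d,d'\leq n$. Choose a prime $\ell$ with $n<\ell<2n$. The genus bound gives
\[
N\geq\ell n^2e_0,
\]
which covers all degrees occurring in Sections \ref{recon} and \ref{ident}.

We evaluate polynomials at the points
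\[
\mathbf d=(d,0,\dots,0),\qquad \mathbf y=(1,2,\dots,n-1,y_n),\quad y_n\in\{n,n+1\}.
\]
At such a point, each $x_I$ in \eqref{barxi} equals $-|I|d/n$ or $d-|I|d/n$. Counting the factors in \eqref{barxi}, we see that
\begin{equation}\label{value}
\bar\Xi(\mathbf d,\mathbf y)\text{ is a product of at most $e_0$ nonzero integers in $[-n,n]$.}
\end{equation}
The same holds for $d'$.

\subsection{Reconstructing the polynomial ring}\label{recon}
For homogeneous $a\in\BA$ of cohomological degree at most $2(N-e_0)$, put
\[
q_a=\overline{\varphi(\sigma(a))}\in A,\qquad q=q_1.
\]

\begin{lem}\label{nonzero}
We have $q\neq 0$.
\end{lem}

\begin{proof}
By Proposition \ref{sigma}(c), the class $c=n^{2g}\sigma(1)$ lies in $L_d$. Lift $\varphi(c)$ to an integral class $c'$ on $\cM_{n,d'}$, and suppose that $q=0$. By Proposition \ref{range}(c), $(c')^\ell$ vanishes modulo $\ell$ on the irreducible locus. By Lemmas \ref{depth} and \ref{quillen}, $(c')^{\ell n^2}$ is then divisible by $\ell$ in $H^*(\cM_{n,d'},\BZ)$. Using \eqref{transfer} and applying $\varphi^{-1}$, we obtain
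\[
n^{2g}c^{\ell n^2}\in\ell L_d.
\]
Proposition \ref{range}(b) now shows that $\ell$ divides $\bar\Xi(\mathbf d,\mathbf y)$. This contradicts \eqref{value}.
\end{proof}

\begin{prop}\label{extend}
There is a graded automorphism $\Psi$ of $A$ such that $\overline{\varphi(c)}=\Psi(\bar c)$ for all $c\in H_d$ of degree at most $2(N-2e_0)$.
\end{prop}

\begin{proof}
By Proposition \ref{sigma}(b), we have
\begin{equation}\label{mult}
q_aq_b=q\,q_{ab}
\end{equation}
whenever $ab$ has cohomological degree at most $2(N-2e_0)$.

Let $a$ be one of the generators $\alpha_j,\beta_j$. Then \eqref{mult} gives $q_a^{e+1}=q^e\,q_{a^{e+1}}$. Suppose that an irreducible polynomial divides $q$ with multiplicity $m$. Then $m\leq\deg q=e$, and its multiplicity in $q_a$ is at least $me/(e+1)>m-1$. Hence $q$ divides $q_a$.

Define a graded endomorphism $\Psi$ of $A$ by $\Psi(a)=q_a/q$ on these generators. We have $q_a=0$ for odd $a$. So \eqref{mult} gives $q_a=q\,\Psi(\bar a)$ for all $a\in\BA$ in the stated range.

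Let $c\in H_d$ lie in that range. By Lemma \ref{depth} and Proposition \ref{range}(a), it pulls back to the class of some $b\in\BA$. Then $c\,\sigma(1)=\sigma(b)$, and hence
\[
\overline{\varphi(c)}\,q=q_b=q\,\Psi(\bar c).
\]
Since $q\neq 0$, this is the required formula.

The same construction for $\varphi^{-1}$ gives an endomorphism $\Psi'$. The composition $\Psi'\Psi$ fixes $\bar\Xi$, and it fixes $\bar\Xi a$ for every generator $a$. So it is the identity. By symmetry, so is $\Psi\Psi'$.
\end{proof}

\subsection{Identifying the automorphism}\label{ident}
Put $n_0'=n/\gcd(n,d')$, and suppose first that $n_0'<n$. We have $q=\Psi(\bar\Xi)$, and $q\beta_2=q_a$ for $a=\Psi^{-1}(\beta_2)$. Both are images of classes on $\cM_{n,d'}$. By Lemma \ref{converse}, $q$ vanishes on $V_{n_0'}$. Thus the automorphism of $\Spec A$ induced by $\Psi$ carries $V_{n_0'}$ onto a component of the zero locus of $\bar\Xi$. Theorems \ref{descent} and \ref{rigid}(a) show that it preserves $V_{n_0'}$, and that $n_0$ divides $n_0'$.

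This divisibility is trivial if $n_0'=n$. By symmetry, $n_0=n_0'$ in all cases.

If $n_0=n$, we conclude by Theorem \ref{main}(b). If $n_0\leq 4$, then \eqref{cond} is automatic. So we may assume $5\leq n_0\leq n/2$. By Theorem \ref{rigid}(b), $\Psi$ is then induced by $(x,y)\mapsto(sx,ty)$.

The elements $\bar\Xi$, $\bar\Xi\alpha_2$, and $\bar\Xi\beta_2$ are homogeneous for both gradings, and each has a nonzero multiple in $B_d$. In their degrees, $\Psi$ carries $B_d$ onto $B_{d'}$. By Lemma \ref{galois}, their eigenvalues under $\Psi$ are $\pm1$. Hence $st=\pm1$ and $t^2=1$, and so
\begin{equation}\label{signs}
s,t\in\{\pm1\},\qquad \Psi(\bar\Xi)=\pm\bar\Xi.
\end{equation}

\subsection{Proof of Theorem \ref{main}(a)}
By \eqref{RR}, the element
\[
w=2d\,\ch_2(\CW)-c_1(\CW)^2=d\alpha_3+\tfrac{d^2}{n}\beta_2-\alpha_2^2
\]
of $\BA$ is integral in $H_{\UU(n)}^*(Z,\BQ)$. In the coordinates \eqref{roots},
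\[
w=d\sum_i\big(x_i+\tfrac dn\big)y_i^2-\Big(\sum_i\big(x_i+\tfrac dn\big)y_i\Big)^2.
\]
This expression is unchanged by adding a constant to all the $y_i$. Put $\delta=(d-sd')/n$ and $\mathbf d'=(d',0,\dots,0)$. By \eqref{signs},
\[
\Psi(w)(\mathbf d',\mathbf y)=d\sum_i(sd_i'+\delta)y_i^2-\Big(\sum_i(sd_i'+\delta)y_i\Big)^2.
\]

Suppose that \eqref{cond} fails. Then $v_p(\delta)<0$ for some prime $p$. Choose $y_n\in\{n,n+1\}$ so that $p\nmid\sum y_i$. The square then has valuation $2v_p(\delta)$, while the first term has valuation at least $v_p(\delta)$. Hence
\[
v_p\big(\Psi(w)(\mathbf d',\mathbf y)\big)\leq-2.
\]

Let $m$ be the largest integer with $2m\leq N-3e_0$. By Proposition \ref{sigma}(c), $n^{2g}\sigma(w^m)$ lies in $L_d$. Its image under $\varphi$ is integral on $\cM_{n,d'}$. By Propositions \ref{extend} and \ref{range}(b), together with \eqref{signs},
\[
n^{2g}\,\bar\Xi(\mathbf d',\mathbf y)\,\Psi(w)(\mathbf d',\mathbf y)^m\in\BZ.
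\]
Taking valuations and using \eqref{value}, we get
\[
N-3e_0-1\leq 2m\leq 2g\,v_p(n)+ne_0.
\]
Since $n\geq 10$, we have $n-1\geq 2v_p(n)+1$. Substituting $N=(n-1)(g-n)-1$ gives
\[
g\leq n^2+(n+3)e_0<4n^2e_0,
\]
contrary to our assumption. Hence \eqref{cond} holds. \qed

\begin{thebibliography}{99}

\bibitem{AB} M. F. Atiyah and R. Bott, {\em The Yang--Mills equations over Riemann surfaces,} Philos. Trans. Roy. Soc. London Ser. A 308 (1983), 523--615.

\bibitem{BJLPZ} I. Banerjee, F. Jackson, A. Larsen, S. Payne, and X. Zhong, {\em Stable cohomology of universal character varieties,} arXiv:2512.13879.

\bibitem{BBD} A. Beilinson, J. Bernstein, and P. Deligne, {\em Faisceaux pervers,} Ast\'erisque 100 (1982).

\bibitem{BDH} I. Biswas, A. Dhillon, and N. Hoffmann, {\em On the essential dimension of coherent sheaves,} J. Reine Angew. Math. 735 (2018), 265--285.

\bibitem{CB} W. Crawley-Boevey, {\em Normality of Marsden--Weinstein reductions for representations of quivers,} Math. Ann. 325 (2003), 55--79.

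\bibitem{F} R. H. Fox, {\em Covering spaces with singularities,} in: A symposium in honor of S. Lefschetz, Princeton Univ. Press, 1957, 243--257.

\bibitem{GM} W. Goldman and J. Millson, {\em The deformation theory of representations of fundamental groups of compact K\"ahler manifolds,} Publ. Math. IH\'ES 67 (1988), 43--96.

\bibitem{HN} G. Harder and M. S. Narasimhan, {\em On the cohomology groups of moduli spaces of vector bundles on curves,} Math. Ann. 212 (1975), 215--248.

\bibitem{H} T. Hausel, {\em Mirror symmetry and Langlands duality in the non-abelian Hodge theory of a curve,} in: Geometric methods in algebra and number theory, Progr. Math. 235, Birkh\"auser, 2005.

\bibitem{Li} J. Li, {\em The space of surface group representations,} Manuscripta Math. 78 (1993), 223--243.

\bibitem{Ma} E. Markman, {\em Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces,} J. Reine Angew. Math. 544 (2002), 61--82.

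\bibitem{M} A. Mellit, {\em Toric stratifications of character varieties,} Publ. Math. IH\'ES 142 (2025), 153--240.

\bibitem{Ne} A. Neeman, {\em The topology of quotient varieties,} Ann. of Math. (2) 122 (1985), 419--459.

\bibitem{Q} D. Quillen, {\em The spectrum of an equivariant cohomology ring I,} Ann. of Math. (2) 94 (1971), 549--572.

\bibitem{Sch} O. Schiffmann, {\em Indecomposable vector bundles and stable Higgs bundles over smooth projective curves,} Ann. of Math. (2) 183 (2016), 297--362.

\bibitem{SZ} J. Shen and S. Zhang, {\em Topology of Galois conjugate character varieties,} arXiv:2607.12154.

\bibitem{Sh} V. Shende, {\em The weights of the tautological classes of character varieties,} Int. Math. Res. Not. 2017, no. 22, 6832--6840.

\bibitem{Si} C. Simpson, {\em Moduli of representations of the fundamental group of a smooth projective variety II,} Publ. Math. IH\'ES 80 (1994), 5--79.

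\end{thebibliography}
\end{document}
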